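\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Step}[1]{\par\smallskip\noindent\emph{Step #1.}}
\newcommand{\Case}[1]{\par\smallskip\noindent\emph{Case #1.}}

\title[Uniqueness Threshold for Fractional Camassa-Holm Equations]{The Sharp Uniqueness Threshold for the Viscous Camassa-Holm Equations with Fractional Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the viscous Camassa-Holm (LANS-$\alpha$) equations in $\R^n$, $n=2,3$, with diffusion $(-\Delta)^s$, $0<s<1$, and with no external force. We prove that Leray-Hopf solutions are unique for all finite-energy data if and only if $s\ge n/4$. More generally, for $\sigma\ge1$, uniqueness holds in $L^\infty_tH^\sigma\cap L^2_tH^{\sigma+s}$ if and only if $\sigma\ge 1+n/2-2s$. For every $s<n/4$ we construct a datum that gives rise to a continuum of global solutions. All of them are smooth for positive time and satisfy the energy equality.
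\end{abstract}

\maketitle

\section{Introduction}

A basic requirement on a regularized fluid model is that the initial state determine the flow. When the diffusion is fractional, whether this holds depends on its order. Energy estimates usually give a sufficient order, and scaling suggests that it cannot be lowered. Proving this is a different task, because one has to exhibit two solutions of the same initial value problem.

We carry out this task for the viscous Camassa-Holm equations in $\R^n$, with $n\in\{2,3\}$ and $s\in(0,1)$:
\begin{align}
&\partial_tv+u\cdot\nabla v+\textstyle\sum_jv_j\nabla u_j+\nabla p=-\nu\Lambda^{2s}v,\qquad v=(1-\alpha^2\Delta)u,\label{CH}\\
&\operatorname{div}u=0,\qquad u|_{t=0}=u_0.\label{data}
\end{align}
Here $\Lambda=(-\Delta)^{1/2}$, $\alpha>0$ is the filter width and $\nu>0$ is the viscosity. With $\mathsf E(u)=\|u\|_{L^2}^2+\alpha^2\|\nabla u\|_{L^2}^2$, smooth solutions obey
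\begin{equation}\label{energy}
\mathsf E(u(t))+2\nu\int_0^t\mathsf E(\Lambda^su)\,dt'=\mathsf E(u_0).
\end{equation}
Weak solutions that satisfy \eqref{energy} with ``$\le$'' are called Leray-Hopf solutions.

The inviscid model is due to Holm, Marsden and Ratiu \cite{HMR}. For $s=1$ it becomes the LANS-$\alpha$ closure model, which is globally well-posed \cite{FHT,MS}. Gan, Lin and Tong \cite{GLT} proved global well-posedness in $C_tH^2\cap L^2_tH^{2+s}$ for $s\ge n/4$; see also \cite{GHMW}. They suggested that this range is sharp. They also asked whether, for small $s$, there are weak solutions like the non-unique Leray solutions of \cite{CDD}. In the inviscid case, Beekie and Novack \cite{BN} obtained non-unique, non-conservative weak solutions by convex integration. We know of no earlier example of non-unique Leray-Hopf solutions of \eqref{CH}, for any $s>0$, even with a force.

More is known for the Navier-Stokes equations. Convex integration gives non-unique Leray solutions for $s<1/3$ \cite{CDD,DR}. Jia and \v Sver\'ak \cite{JS} proposed deducing non-uniqueness from the instability of a self-similar solution. With a singular force, this was done by Vishik \cite{V} for the Euler equations and by Albritton, Bru\'e and Colombo \cite{ABC} for the Navier-Stokes equations; fractional versions are in \cite{AC,KMS}. For $n=3$ and $s=1$, the force was removed in the computer-assisted work of Hou, Wang and Yang \cite{HWY}, and further constructions appear in \cite{CIJP,HQSZ}. These results do not apply to \eqref{CH}, whose nonlinearity and energy are different at small scales.

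Our main result, Theorem \ref{thm:threshold}, shows that $n/4$ is the exact threshold for uniqueness of Leray-Hopf solutions of the unforced equations, in both dimensions. It also identifies every Sobolev class above the energy class in which uniqueness holds. In particular, for $n=3$ and $s<1/4$, uniqueness fails even in $C_tH^2\cap L^2_tH^{2+s}$. The positive half is an energy estimate. The substance is the counterexample, Theorem \ref{thm:nonunique}. Its datum is singular at one point, so it does not decide whether smooth solutions can blow up. We do not treat bounded domains.

We follow the instability strategy of \cite{JS}. The use of a radial vortex of large amplitude, and of a slender three-dimensional copy of a planar instability, comes from \cite{V,ABC}. Without a force, however, the profile cannot be prescribed. We take an exact, discretely self-similar vortex that oscillates rapidly in $\log|x|$, and we prove that it is unstable by homogenizing a fourth-order Rayleigh equation. This is an analogue of the long-wave instability of oscillating shear flows \cite{MeSi,BFY}. Data built from a geometric sequence of critical oscillations also occur in \cite{CP}, with another mechanism. In three dimensions we cut off the corresponding column outside a long, thin, self-similar region. This makes the energy finite for every $s<3/4$. Axisymmetry keeps the cut-off error from triggering the instability, and integration along the axis shows that the instability survives. We pass from linear to nonlinear growth by an inequality of Lasota-Yorke type \cite{LY} and a compactness argument in the spirit of Simon's three-interval lemma \cite{Si}.

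Section \ref{sec:prelim} reformulates the equations. Section \ref{sec:threshold} states the two theorems and proves the uniqueness part. The unstable vortex is built in Section \ref{sec:vortex}, the linear equations near it are studied in Section \ref{sec:linear}, and the counterexample is completed in Section \ref{sec:nonunique}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_p$ for the $L^p$-norm, $\|\cdot\|=\|\cdot\|_2$, $\mathbb P$ for the Leray projection, and $\Delta_i$, $i\ge-1$, for the Littlewood-Paley blocks. Set
\[
\sigma_c=1+\frac n2-2s,\qquad \ell=\ell(t)=t^{1/(2s)}.
\]
Replacing $u$ by $\nu^{-1}u(x,t/\nu)$, we take $\nu=1$. Let $\mu=\alpha^{-2}$. Commuting $\Delta$ with $u\cdot\nabla$ turns \eqref{CH} into the form used in \cite{MS,GLT}:
\begin{equation}\label{eq}
\partial_tu+\Lambda^{2s}u+B(u,u)=0,\qquad B(u,w)=\mathbb P\big[u\cdot\nabla w+(\mu-\Delta)^{-1}\partial_k\mathcal Q_{k\,\cdot}\big],
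\end{equation}
where $\mathcal Q_{ki}=\partial_ku_j\partial_jw_i+\partial_ju_k\partial_jw_i-\partial_ku_j\partial_iw_j$. For divergence-free fields,
\begin{equation}\label{gradB}
\mathcal B(u,w):=\nabla B(u,w)=(u\cdot\nabla)\nabla w+\mathcal T_\mu(\nabla u\otimes\nabla w).
\end{equation}
The Fourier multiplier $\mathcal T_\mu$ satisfies $|\nabla^m\mathcal T_\mu(\xi)|\le C_m|\xi|^{-m}$ uniformly in $\mu\ge0$. As $\mu\to0$, it tends to $\mathcal T_0$ uniformly away from $\xi=0$. We use the right side of \eqref{gradB} also for $\mu=0$ and for fields that do not decay. The scaling
\begin{equation}\label{scaling}
u\mapsto\lambda^{2s-1}u(\lambda x,\lambda^{2s}t),\qquad\mu\mapsto\lambda^2\mu
\end{equation}
preserves \eqref{eq}.

A \emph{weak solution} is a divergence-free distributional solution of \eqref{eq} that is weakly continuous from $[0,\infty)$ to $H^1$. For $\mu>0$ and data in $H^\infty$, the usual energy method gives a unique local solution in $H^\infty$. It depends continuously on the datum, satisfies \eqref{energy}, and continues as long as $\int\|\nabla u\|_\infty dt<\infty$.

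Write $x=(x_h,z)$ with $x_h\in\R^2$, and $r=|x_h|$. If $n=2$, all terms involving $z$ are omitted. Let $R_\vartheta$ be the rotation of $x_h$ by the angle $\vartheta$. A field is \emph{symmetric} if $w\circ R_\pi=R_\pi w$, and \emph{axisymmetric} if $w\circ R_\vartheta=R_\vartheta w$ for all $\vartheta$. If $u=\Omega(r,z)x_h^\perp$, then $(\mu-\Delta)u=\Theta(r,z)x_h^\perp$ for some $\Theta$, and \eqref{CH} gives
\begin{equation}\label{swirl}
B(u,u)=(\mu-\Delta)^{-1}\mathbb P(r^2\Theta\nabla\Omega).
\end{equation}
In the plane this vanishes. In the same way, $\mathcal B(u,u)=0$ for $u=\Omega(r)x_h^\perp+u_3(r)e_3$.

A symmetric field satisfies
\begin{equation}\label{H}
w_h(x)=\mathcal H\nabla w(x):=-\frac12\int_0^\pi(x_h^\perp\cdot\nabla w_h)(R_\vartheta x)\,d\vartheta.
\end{equation}
The operator $r^{-1}\mathcal H$ is bounded on $L^2$ and commutes with functions of $(r,z)$. If $n=3$ and $\nabla w\in L^2$, we always take $w\in L^6$. For a tensor field $W$, put
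\[
[W]=\|\nabla W\|_\infty+\sup\big\{\|(w\cdot\nabla)\nabla W\|:\ w\text{ symmetric},\ \|\nabla w\|\le1\big\},
\]
where $w$ need not be divergence-free. By \eqref{H} and the Hardy and Sobolev inequalities,
\begin{equation}\label{bracket}
[W]\lesssim\|\nabla W\|_\infty+\|r\nabla_h\nabla W\|_\infty+\min\big\{\||x|\partial_z\nabla W\|_\infty,\|\partial_z\nabla W\|_3\big\}.
\end{equation}
For $n=3$ we also have $[W]\lesssim\|\nabla W\|_\infty+\|\nabla^2W\|_3$.

If $U_1$ and $U_2$ solve \eqref{eq} and $w=U_1-U_2$, then $F=\nabla w$ solves
\begin{equation}\label{L}
\partial_tF+U_1\cdot\nabla F+\Lambda^{2s}F+\mathcal T_\mu(\nabla U_1\otimes F+F\otimes\nabla U_2)+(w\cdot\nabla)\nabla U_2=0.
\end{equation}
We regard \eqref{L} as a linear equation with given smooth coefficients $U_1,U_2$. The fields $U_1,U_2,w$ are always symmetric and divergence-free, and $F\in L^2$. Then
\begin{equation}\label{crude}
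\frac d{dt}\|F\|^2+2\|\Lambda^sF\|^2\le C\big(\|\nabla U_1\|_\infty+[U_2]\big)\|F\|^2.
\end{equation}
Equation \eqref{L} is a bounded perturbation of a transport-diffusion equation with Lipschitz drift. So it is well-posed, and mollification justifies energy estimates for its weak solutions \cite{DL}. By the Aubin-Lions lemma, bounded sequences of solutions, with locally uniform bounds on the coefficients, are compact in $L^2_{loc}$ of space-time. Subsequences also converge weakly at each time.

\section{The Uniqueness Threshold}\label{sec:threshold}

Let $X^\sigma=L^\infty_{loc}([0,\infty);H^\sigma)\cap L^2_{loc}([0,\infty);H^{\sigma+s})$. Leray-Hopf solutions belong to $X^1$.

\begin{theorem}[Sharp threshold]\label{thm:threshold}
Let $n\in\{2,3\}$, $s\in(0,1)$, $\alpha,\nu>0$ and $\sigma\ge1$. Weak solutions of \eqref{CH}--\eqref{data} in $X^\sigma$ are determined by their initial data if and only if $\sigma\ge\sigma_c$. Leray-Hopf solutions are determined by their initial data if and only if $s\ge n/4$.
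\end{theorem}

The negative half has the following stronger form.

\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
Let $n\in\{2,3\}$, $0<s<n/4$ and $\alpha,\nu>0$. There is a divergence-free axisymmetric $u_0\in B^{\sigma_c}_{2,\infty}(\R^n)$, smooth away from the origin, for which \eqref{CH}--\eqref{data} has a continuum of distinct global weak solutions. Each of them belongs to $C^\infty((0,\infty);H^\infty)$, satisfies the energy equality \eqref{energy} for all $t\ge0$, and obeys
\begin{equation}\label{dyadic}
\|\Delta_iu(t)\|\le C_N2^{-i\sigma_c}(1+2^i\ell(t))^{-N}\qquad\text{for all }i,N,t.
\end{equation}
In particular, each lies in $C([0,\infty);H^\sigma)\cap X^\sigma$ for every $\sigma<\sigma_c$. For any such $\sigma$, the norm $\|u_0\|_{H^\sigma}$ can be taken arbitrarily small.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
The condition $\sigma_c>1$ is the same as $s<n/4$. So both negative statements follow from Theorem \ref{thm:nonunique}.

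Now let $u_1,u_2\in X^\sigma$ be weak solutions, with $\sigma\ge\max\{1,\sigma_c\}$. Put $w=u_1-u_2$ and $\beta=\min\{s,n/4\}$. Then $g=\sum_{j=1,2}\|u_j\|_{H^{1+n/2-\beta}}$ is locally square integrable in time. We use the product law $H^a\cdot H^b\subset H^{a+b-n/2}$, valid for $a,b<n/2$ and $a+b>0$ \cite[Chapter 2]{BCD}. It gives
\[
\|w\cdot\nabla u_2\|_{H^{1/2-\beta}}\lesssim g\|w\|_{H^{1/2}},\qquad\|\nabla u_j\otimes\nabla w\|_{H^{-1/2}}\lesssim g\|w\|_{H^{1/2+\beta}}.
\]
Bony's decomposition gives
\[
\sum_i2^{i(1-2\beta)}\|[\Delta_i,u_1\cdot\nabla]w\|^2\lesssim g^2\|w\|_{H^{1/2}}^2.
\]
Indeed, the parts of $\nabla u_1$ and $\nabla w$ with frequency below $2^i$ are bounded in $L^\infty$ by $C2^{i\beta}g$ and $C2^{i(n+1)/2}\|w\|_{H^{1/2}}$, which handles the paraproducts. The remainder is written in divergence form and estimated by Bernstein's inequality from $L^1$ to $L^2$.

Apply $\Delta_i$ to $\partial_tw+\Lambda^{2s}w+B(u_1,w)+B(w,u_2)=0$, test with $2^i\Delta_iw$, and sum. With the dyadic form of the norms,
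\[
\frac d{dt}\|w\|_{H^{1/2}}^2+c\|w\|_{H^{1/2+\beta}}^2\le C\|w\|_{H^{1/2}}^2+Cg\|w\|_{H^{1/2}}\|w\|_{H^{1/2+\beta}}.
\]
By the inequalities of Young and Gronwall, $w(0)=0$ implies $w\equiv0$.
\end{proof}

From now on $0<s<n/4$.

\section{An Unstable Planar Vortex}\label{sec:vortex}

Let $J_1,J_2$ be the Bessel functions. We recall \cite[\S13.24]{W} that
\[
m(\zeta):=\int_0^\infty\rho^{\zeta-1}J_2(\rho)\,d\rho=2^{\zeta-1}\frac{\Gamma(1+\zeta/2)}{\Gamma(2-\zeta/2)},\qquad-2<\operatorname{Re}\zeta<\tfrac12.
\]
For large $\gamma$ and $A$, define $U^0=A\,\Omega(r,t)x_h^\perp$, where
\begin{equation}\label{Omega}
\Omega(r,t)=\frac1{|m(i\gamma)|}\int_0^\infty\rho^{2s}e^{-t\rho^{2s}}\cos(\gamma\log\rho)\frac{J_1(r\rho)}{r\rho}\frac{d\rho}\rho.
\end{equation}
Put $K=e^{2\pi/\gamma}$, $\lambda_j=K^j$ and $\theta=K^{2s}$. The field $r^{-1}J_1(r\rho)x_h^\perp$ has Fourier support on $|\xi_h|=\rho$. A partition of unity in $\log\rho$ therefore gives
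\begin{equation}\label{blocks}
U^0(x_h,t)=\sum_{j\in\Z}\lambda_j^{2s-1}\Phi(\lambda_jx_h,\lambda_j^{2s}t).
\end{equation}
Here $\Phi$ is a circular solution of $\partial_t\Phi+\Lambda^{2s}\Phi=0$ in $\R^2$, with Fourier support in an annulus and with Schwartz seminorms $O(e^{-ct})$. Thus $U^0$ is invariant under \eqref{scaling} with $\lambda=K$, and $[U^0]\le C/t$.

By the \emph{planar problem} we mean \eqref{L} with $\mu=0$ and $U_1=U_2=U^0$, for fields $w(x_h,t)$ with $n$ components and $F\in L^2(\R^2)$. Let $\omega<\infty$ be the infimum of all $\omega'$ for which its solutions satisfy
\[
\|F(t)\|\le C(t/t')^{\omega'}\|F(t')\|,\qquad 0<t'<t.
\]
By the remark after \eqref{swirl}, axisymmetric solutions solve the fractional heat equation and do not grow.

\begin{proposition}[Instability]\label{prop:unstable}
There are $\gamma$ and $A$ such that $\omega>2/s$.
\end{proposition}

It is enough to consider complex fields $w=\nabla^\perp\psi$, where $\psi=r\varphi(y)e^{2i\vartheta}$ in polar coordinates and $y=\log r$. Put
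\[
P=\partial_y^4-10\partial_y^2+9,\qquad P_1=\partial_y^4-4\partial_y^2.
\]
Then $\Delta^2\psi=r^{-3}(P\varphi)e^{2i\vartheta}$ and $\|\nabla w\|^2=2\pi\langle P\varphi,\varphi\rangle$. We give $H^2(\R)$ this norm. For $\mu=0$, the nonlinearity transports $\Delta\operatorname{curl}u$, and $\partial_r\Delta\operatorname{curl}U^0=Ar^{-3}P_1\Omega$. So the planar problem reads
\begin{equation}\label{mode}
t\partial_t\varphi+t\Lambda^{2s}\varphi=AL(t)\varphi,\qquad L(t)\varphi=-2iP^{-1}\big(hP\varphi-\varphi P_1h\big),
\end{equation}
where $h(y)=t\Omega(e^y,t)$. Here $\Lambda^{2s}$ acts on $\psi$, and it is nonnegative and self-adjoint.

The derivatives of $h$ vanish at $\pm\infty$. Hence $L(t)$ differs from multiplication by $-2ih$ by a compact operator, and $L+L^*$ is compact. Its spectrum off the imaginary axis thus consists of isolated eigenvalues. Moreover, $L(t)$ is norm continuous and uniformly bounded in $t$. We first describe $h$.

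\begin{lemma}\label{lem:profile}
Let $\gamma\to\infty$, with $t=t(\gamma)$ arbitrary, and translate $y$ so that $r=\gamma\ell e^y$. Let $g(\rho)=\rho^{2s}e^{-\rho^{2s}}$. Then $|h'|\le Ce^{-s|y|/4}$ and $h\to0$ uniformly. Moreover, weakly-$*$ in $L^\infty$,
\[
h'\rightharpoonup0,\qquad(h')^2\rightharpoonup E:=\tfrac12g(e^{-y})^2.
\]
\end{lemma}

\begin{proof}
Use $(J_1(\rho)/\rho)'=-J_2(\rho)/\rho$ in \eqref{Omega}, and write $g(\ell\rho)$ by Mellin inversion. This gives $h'=\operatorname{Re}(e^{i\phi-i\gamma y}G_\gamma(y))$, with a real constant $\phi$ and
\[
G_\gamma(y)=\frac1{4\pi is}\int_{\operatorname{Re}\zeta=\pm s/4}\Gamma\Big(1-\frac\zeta{2s}\Big)\frac{m(\zeta+i\gamma)}{\gamma^\zeta m(i\gamma)}e^{-\zeta y}\,d\zeta.
\]
Either line may be used. By Stirling's formula, the quotient tends to $1$ pointwise and is bounded by $C(1+|\zeta|)^2$, while the first factor decays exponentially. Thus $e^{s|y|/4}|G_\gamma(y)-g(e^{-y})|\to0$ uniformly. The claims follow from the Riemann-Lebesgue lemma and $h(+\infty)=0$.
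\end{proof}

\begin{lemma}\label{lem:frozen}
There are $\gamma$ and $\omega_0>0$ such that, for every $t>0$, the operator $L(t)$ has an eigenvalue with real part greater than $\omega_0$ and no spectrum with real part equal to $\omega_0$.
\end{lemma}

\begin{proof}
\Step1 Write the eigenvalue as $-2ic$ with $\operatorname{Im}c>0$, and put $Y=h-c$. The eigenvalue equation is $YP\varphi=\varphi P_1Y$. With $\varphi=Yf$ it becomes
\begin{equation}\label{Rayleigh}
(Y^2f'')''+\big((4YY''-2Y'^2-10Y^2)f'\big)'+(9Y^2-6YY'')f=0.
\end{equation}
Test with $\bar f$, write $YY''=(YY')'-Y'^2$, and integrate by parts. We obtain $|c|^2\le C(1+|c|)$. So $|c|\le C_0$, uniformly in $t$ and in large $\gamma$.

Equation \eqref{Rayleigh} is equivalent to the following system, in which $f_0=f$ and $Y''$ does not appear:
\begin{equation}\label{system}
\begin{aligned}
f_0'&=f_1,\qquad f_1'=Y^{-2}f_2-4Y^{-1}Y'f_1,\\
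f_2'&=f_3+4Y^{-1}Y'f_2+10(Y^2-Y'^2)f_1+6YY'f_0,\\
f_3'&=-(9Y^2+6Y'^2)f_0-6YY'f_1.
\end{aligned}
\end{equation}
By Lemma \ref{lem:profile}, its coefficients converge weakly-$*$ as $\gamma\to\infty$. The limit system is equivalent to
\begin{equation}\label{homog}
c^2Pf+10(Ef')'+6Ef=0.
\end{equation}
The operator $f\mapsto P^{-1}(10(Ef')'+6Ef)$ is compact and self-adjoint. Its quadratic form is a positive multiple of $\int E(6|f|^2-10|f'|^2)$, which is positive when $f$ is a wide cut-off function. So the values of $c$ in the upper half-plane for which \eqref{homog} has a nonzero $H^2$-solution form a nonempty set $\{ic_j\}$, where the $c_j>0$ can accumulate only at $0$.

\Step2 As $y\to\pm\infty$, the matrix of \eqref{system} approaches a constant matrix with eigenvalues $\lambda\in\{\pm1,\pm3\}$, with error $O(e^{-s|y|/4})$. The eigenvectors are $(1,\lambda,Y_\pm^2\lambda^2,Y_\pm^2(\lambda^3-10\lambda))$, where $Y_\pm=Y(\pm\infty)$. Let $e^{\mp4y}\mathbf f_\pm(y)$ be the exterior product of two solutions decaying at $\pm\infty$, normalized so that $\mathbf f_\pm$ tends to the product of the corresponding eigenvectors.

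Since $\mp4$ are the extreme exponents on $\bigwedge^2\mathbb C^4$, the function $\mathbf f_\pm$ solves a Volterra equation on its half-line, with kernel $O(e^{-s|y'|/4})$ in the integration variable $y'$. The Evans function $\mathbf f_-(0)\wedge\mathbf f_+(0)$ is holomorphic in $\operatorname{Im}c>0$, and its zeros are the eigenvalues. The Neumann series converge uniformly in $\gamma$ and locally uniformly in $c$. Each iterated integral passes to the limit under weak-$*$ convergence of the coefficients. Hence the Evans functions converge locally uniformly to that of \eqref{homog}, for any choice of $t(\gamma)$.

Choose $\omega_0/2\in(0,\max c_j)$ different from all $c_j$. Hurwitz's theorem and the bound $|c|\le C_0$ prove the lemma for large $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unstable}]
Fix $\gamma$ and $\omega_0$ as in Lemma \ref{lem:frozen}. In the time $\tau=A\log t$, equation \eqref{mode} is
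\[
\partial_\tau\varphi=L(t)\varphi-A^{-1}t\Lambda^{2s}\varphi.
\]
Put $N(\tau)=e^{-\omega_0\tau}\|\varphi\|_{H^2}$.

\Step1 There is $T$ such that, for large $A$, no solution has $N(\tau)=\max_{[\tau-T,\tau+T]}N>0$. Otherwise, take counterexamples with $A_j,T_j\to\infty$. By scaling we may assume that the maxima occur at times $t_j\to t_*\in[1,\theta]$. Shift $\tau$ and normalize, so that $\|\varphi_j(0)\|_{H^2}=1$ and $\|\varphi_j(\tau)\|_{H^2}\le e^{\omega_0\tau}$ for $|\tau|\le T_j$.

A subsequence converges weakly, at each $\tau$, to a solution of $\partial_\tau\varphi=L(t_*)\varphi$ on $\R$ that is bounded by $e^{\omega_0\tau}$. By the spectral gap, this solution is zero. On the other hand,
\[
\partial_\tau\|\varphi_j\|_{H^2}^2\le\big((L+L^*)\varphi_j,\varphi_j\big)_{H^2}.
\]
By compactness, the right side tends to zero boundedly on $[-1,0]$. Hence $1\le e^{-2\omega_0}$, a contradiction.

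\Step2 Start at $t=1$ from a unit eigenfunction of $L(1)$ whose eigenvalue has real part above $\omega_0$. Then $N\le C_T$ on $[0,T]$, uniformly in $A$. As $A\to\infty$, the solutions converge weakly to the exponentially growing one. So, for large $A$, $N$ exceeds $C_T$ at some fixed later time. If $N$ tended to zero at infinity, its maximum would contradict Step 1. Therefore $\omega\ge\omega_0A$ for all large $A$.
\end{proof}

We fix these $\gamma$ and $A$. All constants below may depend on them.

\section{Linear Estimates near the Vortex}\label{sec:linear}

Let $\chi\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. For $0\le\ep\le1$, define the divergence-free fields
\begin{equation}\label{Ueps}
U_{(j)}=\chi(\ep\lambda_jz)\lambda_j^{2s-1}\Phi(\lambda_jx_h,\lambda_j^{2s}t),\qquad U^\ep=\sum_{j\in\Z}U_{(j)}.
\end{equation}
If $n=2$, we take $\ep=0$. Uniformly in $\ep$,
\begin{gather}
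[\nabla^mU_{(j)}]\le C_m\lambda_j^{2s+m}e^{-c\lambda_j^{2s}t},\qquad\|\partial_z\nabla U^\ep\|_3\le C\ep^{2/3}t^{-1},\label{blockbound}\\
r^{-1}|U^\ep|+|\nabla U^\ep|+r|\nabla_h\nabla U^\ep|\le C(\ell+r+\ep|z|)^{-2s}.\label{decay}
\end{gather}

\begin{definition}
The coefficients $(\mu,U_1,U_2)$ of \eqref{L} are \emph{$\eta$-admissible} on a time interval if there is $\ep\le\eta$ such that, on that interval, the fields $W_i=U_i-U^\ep$ satisfy
\[
\mu\ell^2\le\eta,\qquad t\|\nabla W_1\|_\infty\le\eta,\qquad t[W_2]\le\eta,\qquad t|W_1|\le\eta(\ell+r+\ep|z|).
\]
\end{definition}

This notion is invariant under \eqref{scaling} with $\lambda\in K^{\Z}$. As $\eta\to0$, bounded sequences of solutions have subsequences that converge to solutions of the \emph{limit problem}, which is \eqref{L} on $\R^n$ with $\mu=0$ and $U_1=U_2=U^0$.

\begin{lemma}\label{lem:energy}
For each $\delta>0$ there are $R$, $C_\delta$ and $\eta>0$ with the following property. Let $D(t)=\{r+\ep|z|\le R\ell\}$. For $\eta$-admissible coefficients,
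\begin{equation}\label{E}
\frac d{dt}\|F\|^2+2\|\Lambda^sF\|^2\le\frac{2\delta}t\|F\|^2+\frac{C_\delta}t\|F\|_{L^2(D(t))}^2.
\end{equation}
If $n=3$, then also
\begin{equation}\label{Ew}
\begin{split}
\frac d{dt}\|xF\|^2+2\|\Lambda^s(xF)\|^2\le{}&\frac{2\delta}t\|xF\|^2+\frac{C_\delta}t\|zF\|_{L^2(D(t))}^2\\
&+C_\delta\ell^2\big(t^{-1}\|F\|^2+\|\Lambda^sF\|^2\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Outside $D(t)$, the right side of \eqref{decay} is at most $CR^{-2s}/t$. Together with \eqref{H} and \eqref{blockbound}, this proves \eqref{E}.

For \eqref{Ew}, multiply \eqref{L} by $x_i$. Hardy's inequality in Fourier space gives $\|\Lambda^{-1}G\|\lesssim\|xG\|$. Hence $\|x\mathcal T_\mu G\|\lesssim\|xG\|$ and $\|\nabla(|x|w)\|\lesssim\|xF\|$. So the last two terms of \eqref{L} are treated as before, with $|x|w$ in place of $w$ and with $|x|\le R\ell+|z|$ on $D(t)$. The commutator with the transport term is $(U_1)_iF$, and it obeys the same bound. The commutator with $\Lambda^{2s}$ has symbol $O(|\xi|^{2s-1})$, and for any $\delta'>0$,
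\[
t|\xi|^{2s-1}\le\delta'|\xi|^{-1}+C_{\delta'}\ell(1+t^{1/2}|\xi|^s).
\]
Young's inequality gives \eqref{Ew}. The same bounds make \eqref{L} well-posed in the weighted space.
\end{proof}

\subsection{Reduction to the plane}

In this subsection $n=3$. We treat symmetric and axisymmetric solutions together, putting $\omega_*=\omega$ for the former and $\omega_*=0$ for the latter.

Let $V^Z(x_h,t)$ be the planar field obtained from $U^\ep$ by replacing $\ep z$ with a constant $Z$. The \emph{$(k,Z)$-problem} is \eqref{L} with $\mu=0$ and $U_1=U_2=V^Z$, for solutions $e^{ikz}F(x_h,t)$ with $F\in L^2(\R^2)$. The constraints that $e^{ikz}F$ be curl-free and trace-free are part of the problem. By \eqref{H}, it is a closed equation for $F$. The $(0,0)$-problem is the planar problem.

\begin{lemma}\label{lem:fiber}
For every $\delta>0$, solutions of the $(k,Z)$-problem satisfy
\[
\|F(t)\|\le C_\delta(t/t')^{\omega_*+\delta}\|F(t')\|,\qquad0<t'<t,
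\]
uniformly in $k,Z\in\R$.
\end{lemma}

\begin{proof}
Inequality \eqref{E} holds for these problems, with $D(t)=\{r\le R\ell\}$. Let $(k_j,Z_j)\to(0,0)$ and $\|F_j(1)\|\le1$. A subsequence converges in $L^2_{loc}$ to a planar solution, whose norm is at most $C_\delta t^{\omega_*+2\delta}$. Integrating \eqref{E} gives
\[
\limsup\|F_j(T)\|\le C'_\delta T^{\omega_*+2\delta},
\]
with $C'_\delta$ independent of $T$. Fix $T\in\theta^{\mathbb N}$ with $T^\delta>C'_\delta$. Then there is $\kappa>0$ such that $\|F(T)\|\le T^{\omega_*+3\delta}\|F(1)\|$ whenever $|k|,|Z|\le\kappa$.

By scaling and iteration, this proves the bound, with $3\delta$ in place of $\delta$, on the time interval where $|Z|/\kappa\le\ell\le\kappa/|k|$. At other times we use
\[
\frac d{dt}\|F\|\le\big(C(\ell+|Z|)^{-2s}-|k|^{2s}\big)\|F\|.
\]
The positive part of the bracket has integral at most $C(\kappa)$ over $\{\ell\le|Z|/\kappa\}$ and over $\{\ell\ge\kappa/|k|\}$.
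\end{proof}

\begin{lemma}\label{lem:slender}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $T\ge1$, and let $F_j$ solve \eqref{L} on $[1,T]$ with $\eta_j$-admissible coefficients, where $\eta_j\to0$.
\begin{enumerate}
\item[(a)] If $\|F_j(1)\|\le1$, then $\limsup\|F_j(T)\|\le C_\delta T^{\omega_*+2\delta}$.
\item[(b)] If $\|xF_j(1)\|\le1$ and $\|F_j(1)\|\to0$, then $\limsup\|xF_j(T)\|\le C_\delta T^{\omega_*+2\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $G_j=F_j$ in case (a) and $G_j=zF_j$ in case (b). By Lemma \ref{lem:energy}, $G_j$ is bounded in $L^\infty_tL^2\cap L^2_tH^s$. In case (b), $xF_j$ is bounded and $F_j\to0$ in this space. Let $M(t)=Ct^{\omega_*+2\delta}$ be the bound from Lemma \ref{lem:fiber}. After integrating \eqref{E} or \eqref{Ew}, it suffices to prove that
\begin{equation}\label{localgoal}
\limsup_j\int_1^T\|G_j\|_{L^2(D(t))}^2\frac{dt}{t^{1+2\delta}}\le M_*:=\int_1^TM(t)^2\frac{dt}{t^{1+2\delta}}.
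\end{equation}

\Step1 Choose $L_j\to\infty$ with $\eta_jL_j\to0$, and a real $b\in C_c^\infty(-1,1)$ with $\|b\|=1$. For $\mathsf p=(z_0,k)$, set
\[
G^{\mathsf p}(x_h)=(2\pi L_j)^{-1/2}\int G(x_h,z)\,b\Big(\frac{z-z_0}{L_j}\Big)e^{-ikz}\,dz.
\]
This is an isometry from $L^2(dz)$ into $L^2(d\mathsf p)$. It preserves both symmetry classes, and
\begin{equation}\label{GaborHs}
\int\big(\|G^{\mathsf p}\|_{H^s(\R^2)}^2+|k|^{2s}\|G^{\mathsf p}\|^2\big)d\mathsf p\le C\|G\|_{H^s(\R^3)}^2.
\end{equation}
Let $S_j=\{|k|\le R',\ \ep_j|z_0|\le R'\}$, where $R'\ge R\ell(T)+1$ is fixed. If a symbol $a(k)$ has a polynomially bounded derivative, Plancherel's theorem gives
\begin{equation}\label{symbol}
\|(a(-i\partial_z)G)^{\mathsf p}-a(k)G^{\mathsf p}\|_{L^2(S_j)}\le CL_j^{-1}\|G\|_{L^2(dz)}.
\end{equation}

\Step2 Insert $G_j^{\mathsf p}$ into the $(k,\ep_jz_0)$-problem, including its constraints, and test in $x_h$ with a function $\phi$ such that $\hat\phi\in C_c^\infty(\R^2\setminus\{0\})$. We claim that the residual tends to zero in $L^2(S_j\times(1,T))$. We list its terms.

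For $\xi_h\in\operatorname{supp}\hat\phi$, all multipliers are smooth in $k$, and $\mathcal T_{\mu_j}\to\mathcal T_0$ uniformly. So \eqref{symbol} lets us replace $-i\partial_z$ by $k$. On the support of the window, with $Z=\ep_jz_0$ and $\mathsf p\in S_j$,
\[
\frac{|U_1-V^Z|}{1+r}+|\nabla U_1-\nabla V^Z|+|\nabla U_2-\nabla V^Z|+r|\nabla_h\nabla(U^{\ep_j}-V^Z)|\le C\eta_jL_j.
\]
Write the transport term in divergence form and use Plancherel's theorem in $k$ for each $z_0$. This lets us freeze the coefficients. By \eqref{blockbound}, the last term of \eqref{L} differs from $(\mathcal HF_j\cdot\nabla_h)\nabla U^{\ep_j}$ by $O(\eta_j^{2/3})$ in $L^2$. In case (b), this remains true after multiplication by $z$. Finally, in case (b) there are commutators with $z$. The commutator with the transport term is $(W_1)_3F_j=O(\eta_j)$ in $L^2$. The others are multipliers, smooth for $\xi_h\in\operatorname{supp}\hat\phi$, applied to bounded multiples of $F_j$. They tend to zero because $F_j$ does. This proves the claim.

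The functions $\phi$ are dense in the Schwartz class for the norm $\|\phi\|_{H^2}+\|r\nabla\phi\|$. So a countable family $\{\phi_i\}$ of them suffices to identify weak solutions. Let $e_j(\mathsf p)$ be the sum of the squared $L^2_t$-norms of the residuals for $i\le i_j$. If $i_j\to\infty$ slowly enough, there are positive $\bar e_j\to0$ with $\int_{S_j}e_j\le\bar e_j$.

\Step3 Suppose that \eqref{localgoal} fails, and put
\[
O_j(\mathsf p)=\int_1^T\|G_j^{\mathsf p}\|_{L^2(r\le R\ell)}^2\frac{dt}{t^{1+2\delta}}.
\]
By \eqref{GaborHs}, we can choose $R'$ so large that, along a subsequence, $\int_{S_j}O_j$ exceeds $M_*$ by a fixed amount. Since $\int\|G_j^{\mathsf p}(1)\|^2d\mathsf p\le1$, there are $\kappa>0$ and $\mathsf p_j\in S_j$ with
\[
O_j(\mathsf p_j)>M_*\|G_j^{\mathsf p_j}(1)\|^2+\kappa\|G_j^{\mathsf p_j}\|_{L^2_tH^s}^2+\kappa\,e_j(\mathsf p_j)/\bar e_j.
\]
The functions $G_j^{\mathsf p_j}/O_j(\mathsf p_j)^{1/2}$ are bounded in $L^2_tH^s$, and their residuals tend to zero. Their pairings with each $\phi_i$ are bounded in $H^1_t$. So a subsequence converges strongly in $L^2_{loc}$, and weakly at $t=1$, to a solution $G$ of some $(k,Z)$-problem. It satisfies
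\[
1=\int_1^T\|G\|_{L^2(r\le R\ell)}^2\frac{dt}{t^{1+2\delta}}\ge M_*\|G(1)\|^2+\kappa\|G\|_{L^2_tH^s}^2.
\]
By Lemma \ref{lem:fiber}, the integral is at most $M_*\|G(1)\|^2$. Hence $G=0$, a contradiction.
\end{proof}

\begin{proposition}[Axisymmetric stability]\label{prop:stable}
Let $n=3$ and $\delta>0$. There are $\eta,C>0$ such that axisymmetric solutions of \eqref{L}, with coefficients that are $\eta$-admissible on $[t',t]$, satisfy $\|F(t)\|\le C(t/t')^\delta\|F(t')\|$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:slender}(a) with $\omega_*=0$ and $\delta/3$. Choose $T\in\theta^{\mathbb N}$ with $T^{\delta/3}>C_{\delta/3}$. For small $\eta$ we get $\|F(T)\|\le T^\delta\|F(1)\|$. Now scale and iterate, using \eqref{crude} on the two end intervals.
\end{proof}

\subsection{Persistence of growth}

We return to $n\in\{2,3\}$ and to symmetric solutions. Define
\[
\mathcal N(t)=\|F(t)\|\quad\text{if }n=2,\qquad\mathcal N(t)=\|(\ell^2+|x|^2)^{1/2}F(t)\|\quad\text{if }n=3.
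\]
The next result says that a suitable perturbation, however early it is introduced, is controlled by its size on a fixed compact set near the final time.

\begin{proposition}[Persistence of growth]\label{prop:growth}
There are a nonzero, real, symmetric, divergence-free Schwartz field $w_*$ and numbers $\omega_1>2/s$, $\eta_*>0$, $T_*>1$ with the following property. Let $t_-\in\theta^{\Z}$ and $t_+\ge T_*t_-$. Let $F=\nabla w$ solve \eqref{L} on $[t_-,t_+]$ with $\eta_*$-admissible coefficients, and let $w(t_-)$ be a multiple of $w_*(x/\ell(t_-))$. Then
\begin{equation}\label{observe}
\max_{[t_-,t_+]}t^{-\omega_1}\mathcal N(t)\le C\|F\|_{L^2(Q)},
\end{equation}
where $C$ and the compact set $Q\subset\R^n\times(0,t_+]$ depend only on $t_+$.
\end{proposition}

\begin{proof}
Let $(\omega_-,\omega_+)=(2/s,\omega)$ if $n=2$, and $(\omega_-,\omega_+)=(\omega+\frac1{8s},\omega+\frac1{4s})$ if $n=3$. By Lemma \ref{lem:energy}, for small $\eta$ the norm $\mathcal N$ grows by at most a fixed factor on each interval $[t,\theta t]$.

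\Step1 There is $C_*$ such that, for each $T\in\theta^{\mathbb N}$ and some $\eta=\eta(T)>0$, solutions with $\eta$-admissible coefficients satisfy
\begin{equation}\label{LY}
\mathcal N(T)\le C_*T^{\omega_-}\mathcal N(1)+\eta^{-1}\|F\|_{L^2(\{|x|\le1/\eta\}\times(1,T))}.
\end{equation}
Otherwise there are solutions with $\eta_j\to0$, $\mathcal N_j(1)=1$, $\mathcal N_j(T)>C_*T^{\omega_-}$ and $F_j\to0$ in $L^2_{loc}$. If $n=2$, this contradicts \eqref{E}. If $n=3$, the bound on $xF_j$ gives $F_j\to0$ in $L^2(\R^3\times(1,T))$, and then $\|F_j(\theta)\|\to0$ by \eqref{crude}. Lemma \ref{lem:slender}(b), started at time $\theta$, gives a contradiction if $C_*$ is large. The required size of $C_*$ does not depend on $T$.

\Step2 Consider the limit problem. Let $\mathcal M$ be its solution map from $t=1$ to $t=\theta$, followed by the dilation $x\mapsto Kx$ and normalized so that $\mathcal M^iF(1)$ has norm $\mathcal N(\theta^i)$. The last term of \eqref{LY} is the norm of a compact operator applied to $F(1)$. So the essential norm of $\mathcal M^i$ is at most $C_*\theta^{i\omega_-}$. Outside the disc of radius $\theta^{\omega_-}$, the spectrum of $\mathcal M$ therefore consists of isolated eigenvalues of finite multiplicity.

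Choose $\omega_1\in(\omega_-,\omega_+)$ so that $\mathcal M$ has no spectrum of modulus $\theta^{\omega_1}$, and put $N=t^{-\omega_1}\mathcal N$. Then the only solution of the limit problem on $(0,\infty)$ with $N$ bounded is zero.

We next choose $w_*$ so that $N$ is unbounded as $t\to\infty$ for the solution of the limit problem with $w(1)=w_*$. The argument just given for $n=2$ also applies to the planar problem with three components. In either case, the planar period map has spectral radius $\theta^\omega$, and so it has an eigenvalue of this modulus. Data of the form $\nabla^\perp\psi$, or $(\nabla^\perp\psi,\Delta\phi)$ if $n=3$, with $\psi,\phi$ even Schwartz functions, are dense. Choose a real one that is not annihilated by a corresponding adjoint eigenvector. Its planar solution has norm at least $c\theta^{i\omega}$ at time $\theta^i$. For $n=2$, this datum is $w_*$.

For $n=3$, take $a\in C_c^\infty(\R)$ with $\int a=1$, and set
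\[
w_*=\big(a(z)\nabla^\perp\psi-a'(z)\nabla_h\phi,\ a(z)\Delta_h\phi\big).
\]
Since $U^0$ does not depend on $z$, the function $\int F\,dz$ is the planar solution just chosen. By the Cauchy-Schwarz inequality,
\[
\Big\|\int F\,dz\Big\|_{L^2(\R^2)}\le(\pi/\ell)^{1/2}\mathcal N(t).
\]
In both dimensions we conclude that $\mathcal N(\theta^i)\ge c\theta^{i\omega_+}$.

\Step3 Let $C_1$ bound the growth of $N$ on intervals $[t,\theta t]$. Fix $T_1\in\theta^{\mathbb N}$ with $C_1C_*T_1^{\omega_--\omega_1}\le1/2$. Apply \eqref{LY}, rescaled, on the window that ends at the last power of $\theta$ not exceeding $t$. For small $\eta$ this gives
\begin{equation}\label{half}
N(t)\le\tfrac12\max_{[t/(\theta T_1),\,t]}N+C(t)\|F\|_{L^2(\{|x|\le C\ell(t)\}\times(t/(\theta T_1),\,t))},
\end{equation}
with $C(t)$ locally bounded on $(0,\infty)$.

We claim that, for some $T$ and all small $\eta$, no solution has $N(t)=\max_{[t/T,tT]}N>0$. Otherwise, take counterexamples with $\eta_j\to0$ and $T_j\to\infty$, scaled so that $t_j\in[1,\theta]$ and $N_j(t_j)=1$. By Step 2 they converge to zero in $L^2_{loc}$. Then \eqref{half} gives $1\le1/2$.

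\Step4 By scaling, let $t_-=1$ and $w(1)=w_*$. For small $\eta$ we have $N\le C_TN(1)$ on $[1,T]$. By Step 2, the solution of the limit problem has $N>C_TN(1)$ at some time $t_*$. By weak lower semicontinuity, the same holds for all $\eta_*$-admissible coefficients if $\eta_*$ is small.

Take $T_*\ge\max\{t_*,\theta TT_1\}$. The maximum of $N$ on $[1,t_+]$ is not attained in $[1,T]$. By Step 3 it is not attained in $[T,t_+/T]$. So it is attained in $[t_+/T,t_+]$, and \eqref{half} at that time gives \eqref{observe}.
\end{proof}

\section{Non-uniqueness}\label{sec:nonunique}

Let $\mu\in(0,1]$, and put $d=\frac n{4s}-1>0$. Our datum is
\begin{equation}\label{datum}
u_0=\sum_{j\ge0}U_{(j)}(\cdot,0).
\end{equation}
It is a lacunary sum of dilates of one Schwartz field. So it is smooth away from the origin and lies in $B^{\sigma_c}_{2,\infty}$, and the series converges in $H^1$.

We shall use the following compactness fact twice. Let $u^j$ be smooth solutions on $[t_j,\infty)$, with $t_j\to0$, that satisfy \eqref{dyadic} uniformly, and suppose that $u^j(t_j)\to u_0$ in $H^1$. Then a subsequence converges locally smoothly for $t>0$ to a solution $u\in C^\infty((0,\infty);H^\infty)$ satisfying \eqref{dyadic}. Since $\partial_tu^j$ is bounded in $H^{-2}$, we have $u(0)=u_0$. By \eqref{dyadic}, $u\in C([0,\infty);H^\sigma)\cap X^\sigma$ for all $\sigma<\sigma_c$. The energy equality holds between positive times, and it extends to $t=0$ because $\sigma_c>1$.

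For a divergence-free field $V$, let $\mathcal E(V)=(\partial_t+\Lambda^{2s})\nabla V+\mathcal B(V,V)$. For a perturbation $w$ we use the scale-invariant norms
\[
a_m(t)=t\ell^{m-n/2}\|\nabla^{m+1}w(t)\|,\qquad\text{so that}\quad a_0=t^{-d}\|\nabla w\|.
\]
Then $t\|\nabla w\|_\infty\lesssim a_0+a_2$. If $n=3$, then also $t\ell^{-1}\|w\|_\infty\lesssim a_0+a_2$ and $t\ell^m[\nabla^mw]\lesssim a_0+a_{m+2}$.

\begin{lemma}\label{lem:smoothing}
Let $V$ and $w$ be smooth, symmetric and divergence-free, and let $V+w$ solve \eqref{eq}. Suppose that $[\nabla^mV]\le C_mt^{-1}\ell^{-m}$ for all $m\ge0$. As long as $t\|\nabla w\|_\infty\le1$, we have
\[
ta_m'\le-a_m+C_m'a_0+t^2\ell^{m-n/2}\|\nabla^m\mathcal E(V)\|,\qquad m\ge1.
\]
\end{lemma}

\begin{proof}
The field $F=\nabla w$ solves \eqref{L} with $U_1=V+w$, $U_2=V$ and source $-\mathcal E(V)$. Apply $\nabla^m$ and test with $\nabla^mF$. The pure transport term drops out. By the Gagliardo-Nirenberg inequalities, the other terms quadratic in $w$ have $L^2$-norm at most $C\|F\|_\infty\|\nabla^mF\|$. The terms involving $V$ have norm at most $Ct^{-1}\sum_{i\le m}\ell^{i-m}\|\nabla^iF\|$. Interpolation in these terms and in the dissipation gives
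\[
ta_m'\le-a_m(a_m/a_0)^{2s/m}+C(a_0+a_m)+t^2\ell^{m-n/2}\|\nabla^m\mathcal E(V)\|.
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{The axisymmetric solution}

For $n=3$, the cut-off vortex solves the equation only approximately. When $s$ is small, its error decays too slowly in space for an $L^2$ argument. We correct this by finitely many Picard iterations.

\begin{lemma}\label{lem:approx}
Let $n=3$, $0<\ep\le1$ and $U=\sum_{j=0}^JU_{(j)}$. There is an axisymmetric divergence-free $W\in C^1([0,\infty);H^\infty)$, with $W(0)=0$, such that for all $m\ge0$ and $t>0$,
\begin{gather}
t\ell^m[\nabla^mW]+t^2\ell^{m-3/2}\|\nabla^m\mathcal E(U+W)\|\le C_m\ep^{1/2},\label{W1}\\
t|W|\le C\ep^c(\ell+r+\ep|z|),\label{W2}\\
|\nabla^{m+1}(U+W)|\le C_{m,\ep}(\ell+|x|)^{-2s-m}.\label{W3}
\end{gather}
Here $c>0$, no constant depends on $J$ or $\mu$, and only $C_{m,\ep}$ depends on $\ep$.
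\end{lemma}

\begin{proof}
All velocity fields in this proof are axisymmetric and equivariant under the reflection $z\mapsto-z$.

\Step1 Let $\mathcal D$ consist of the vector fields $\ell\partial_i$, $x_a\partial_b$ and $x_i\partial_z$, where $a,b\le2$ and $i\le3$. Their span is closed under commutators. For a function $\kappa$ of $t$ and $\ep$, write $G\in\mathcal O_p(\kappa)$ if
\[
\|\Xi_1\cdots\Xi_NG(t)\|_p\le C_N\,\kappa\,(\ell^3/\ep)^{1/p}\qquad\text{for all }N\ge0,\ \Xi_i\in\mathcal D,\ t>0,
\]
uniformly in $\ep,J,\mu$. Summing over $j$ gives $\nabla U\in\mathcal O_p(t^{-1})$ whenever $1/p<2s/3$. We need three rules.

(i) For $p\le q\le\infty$, we have $\mathcal O_p(\kappa)\subset\mathcal O_q(\ep^{1/q-1/p}\kappa)$. This is Sobolev's inequality at scale $\ell$.

(ii) Let $\nabla u\in\mathcal O_p(\kappa)$ and $\nabla w\in\mathcal O_q(\kappa')$, with $1/\bar p=1/p+1/q\in(0,1)$. Then $\mathcal B(u,w)\in\mathcal O_{\bar p}(\kappa\kappa')$. Indeed, \eqref{H} and the formula $u_3=z\int_0^1(\partial_zu_3)(x_h,\rho z)\,d\rho$ express $u\cdot\nabla$ as a combination of the linear fields in $\mathcal D$. By Minkowski's inequality, the coefficients lie in $\mathcal O_p(\kappa)$. Commuting a linear vector field with a Mikhlin multiplier gives another such multiplier. So the rule follows from H\"older's inequality and Mikhlin's theorem.

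(iii) If $G\in\mathcal O_p(\ep t^{-2})$ and $2s/3<1/p<1$, then $\int_0^te^{-(t-t')\Lambda^{2s}}G(t')\,dt'\in\mathcal O_p(\ep t^{-1})$. The linear fields are commuted as in (ii). The fields $\ell\partial_i$ are put on the semigroup for $t'<t/2$ and on $G$ for $t'>t/2$. The integral converges at $t'=0$ because $3/(2sp)>1$.

\Step2 We show that $\mathcal E(U)\in\mathcal O_p(\ep t^{-2})$ for $0<1/p<\min\{4s/3,1/2\}$. Expand \eqref{swirl} in pairs of blocks. Collect the pairs whose larger index is $j$, and rescale so that $\lambda_j=1$. Their contribution to $r^2\Theta\nabla\Omega$ is a Schwartz function of $(x_h,\ep z)$, with seminorms $O(e^{-ct})$. Its vertical component carries a factor $\ep$. Its horizontal part is radial, so it is the horizontal gradient of a Schwartz function of $(x_h,\ep z)$. Modulo a full gradient, the contribution is therefore $\ep S(x_h,\ep z,t)e_3$, where $S$ has Schwartz seminorms $O(e^{-ct})$.

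The linear fields in $\mathcal D$ preserve this class of functions. The kernel of $\nabla(\mu-\Delta)^{-1}\mathbb P$ is $O(|x|^{-2})$ uniformly in $\mu$, and so are the kernels of its iterated commutators with linear fields. Since $\int|x|^{-2}dz=\pi/r$, Minkowski's inequality bounds the resulting $L^p$-norms by $C\ep^{1-1/p}e^{-ct}$ for $p>2$.

The linear error of the block is $(\Lambda^{2s}-(-\Delta_h)^s)U_{(j)}$. Since $\hat\Phi$ is supported in an annulus, this is again $\ep$ times a Schwartz function of $(x_h,\ep z)$, with the same bounds. We now undo the scaling and sum. The claim follows from
\[
\sum_j\lambda_j^{4s-3/p}(1+\ell\lambda_j)^Ne^{-c\lambda_j^{2s}t}\le C_Nt^{-2}\ell^{3/p}.
\]

\Step3 Since $s<3/4$, we can fix $p_1$ with $2s/3<1/p_1<\min\{4s/3,1/2\}$. Choose an integer $I$ so large that $1/q:=(1/2-1/p_1)/I<2s/3$. Put $1/p_{i+1}=1/p_i+1/q$, so that $p_{I+1}=2$. Let $V_1=U$. For $i\le I$, let $V_{i+1}=V_i+W^i$, where
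\[
(\partial_t+\Lambda^{2s})W^i=-(\partial_t+\Lambda^{2s})V_i-B(V_i,V_i),\qquad W^i(0)=0.
\]
Then $\mathcal E(V_{i+1})=\mathcal B(V_{i+1},W^i)+\mathcal B(W^i,V_i)$. Rules (i)--(iii) give, by induction,
\[
\mathcal E(V_i)\in\mathcal O_{p_i}(\ep t^{-2}),\qquad\nabla W^i\in\mathcal O_{p_i}(\ep t^{-1}),\qquad\nabla V_{i+1}\in\mathcal O_q(t^{-1}).
\]
Set $W=\sum_{i\le I}W^i$. Then \eqref{W1} follows from (i) and \eqref{bracket}.

By \eqref{W1}, it is enough to prove \eqref{W2} on the axis. Each $W^i$ vanishes at $x=0$. If $p_i>3$, Morrey's inequality gives
\[
t|W^i(0,z)|\lesssim\ep^{2/p_i}\ell^{3/p_i}(\ep|z|)^{1-3/p_i}.
\]
If $p_i\le3$, we first pass to $L^4$ by (i), and obtain $t|W^i(0,z)|\lesssim\ep^{1/4}\ell^{3/4}(\ep|z|)^{1/4}$.

\Step4 For \eqref{W3}, let the constants depend on $\ep$, and add all linear vector fields to $\mathcal D$. Rules (i) and (iii) and Step 2 are unchanged. Rule (ii) still holds when $p>3$, because $u=\int_0^1x\cdot(\nabla u)(\rho x)\,d\rho$. We can write $1/p_1=1/p+1/p'$ with $p>3$ and $1/p,1/p'<2s/3$. Induction then gives $\nabla W^i\in\mathcal O_{p_1}(t^{-1})$ for all $i$, in the enlarged sense. Sobolev's inequality on the ball $|x|\le\ell$ and on dyadic shells yields
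\[
|\nabla^{m+1}W|\le C_{m,\ep}t^{-1}\ell^{3/p_1}(\ell+|x|)^{-3/p_1-m}.
\]
Since $3/p_1>2s$, this gives \eqref{W3} for $W$. For $U$, the bound follows by summing \eqref{Ueps}.
\end{proof}

\begin{proposition}[The axisymmetric solution]\label{prop:base}
For each $\eta>0$ there are $t_0\in(0,1)$ and $\ep$, with $\ep>0$ if $n=3$, such that the following holds for every $\mu\in(0,1]$. The datum \eqref{datum} has a global axisymmetric solution $u$ that is smooth for $t>0$ and satisfies \eqref{energy} and \eqref{dyadic}. The coefficients $(\mu,u,u)$ are $\eta$-admissible on $(0,t_0]$. For all $t>0$,
\begin{equation}\label{basebounds}
[\nabla^mu]\le C_mt^{-1}\ell^{-m},\qquad t\Big[u-\sum_{j\ge0}U_{(j)}\Big]\le\eta.
\end{equation}
\end{proposition}

\begin{proof}
If $n=3$, first decrease $\eta$ so that Proposition \ref{prop:stable} holds with $\delta=d/2$. Let $U=\sum_{j=0}^JU_{(j)}$. By \eqref{blockbound}, we can choose $t_0$, independently of $\ep$ and $J$, so that
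\[
\ell(t_0)^2\le\eta,\qquad t[U^\ep-U]\le\eta/2\quad\text{on }I_J=[\lambda_J^{-2s}/t_0,\,t_0].
\]
The integral of $[U]$ over $(0,\infty)\setminus I_J$ is at most $C(t_0)$. Also, $U^\ep-U$ vanishes on the axis. Let $u^J$ be the smooth solution with datum $U(\cdot,0)$.

\Case1 Let $n=2$. Then $u^J=U$ by \eqref{swirl}. Put $V=U$ and $w=0$. The bound \eqref{W3} holds for $V$.

\Case2 Let $n=3$. Put $V=U+W$ as in Lemma \ref{lem:approx}, and $w=u^J-V$. Then $F=\nabla w$ solves \eqref{L} with $U_1=u^J$, $U_2=V$, source $-\mathcal E(V)$ and zero datum. By \eqref{W1}, $\|\mathcal E(V)\|\le C\ep^{1/2}t^{d-1}$. For fixed $J$ the coefficients are bounded near $t=0$. So $a_0\le C\ep^{1/2}$ for a short time, and $a_m\to0$ as $t\to0$ for $m\ge2$.

Consider the maximal interval on which $a_0+a_2\le\ep^{1/4}$. If $\ep$ is small, \eqref{W1} and \eqref{W2} show that the coefficients are $\eta$-admissible on its intersection with $I_J$. There we use Proposition \ref{prop:stable}. Elsewhere we use \eqref{crude} and
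\[
\|\nabla U_1\|_\infty+[U_2]\le2[U]+C\ep^{1/4}/t.
\]
So the solution map on axisymmetric fields has norm at most $C(t/t')^{d/2}$ on the whole interval, with $C$ independent of $\ep$ and $J$. Duhamel's formula gives
\[
\|F(t)\|\le C\ep^{1/2}\int_0^t(t/t')^{d/2}t'^{\,d-1}dt'\le C\ep^{1/2}t^d.
\]
Thus $a_0\le C\ep^{1/2}$, and Lemma \ref{lem:smoothing} gives $a_m\le C_m\ep^{1/2}$ for $m\ge2$. For small $\ep$ this improves the assumed bound. Hence $u^J$ is global, and these estimates hold for all $t>0$.

\smallskip
In both cases it remains to check \eqref{dyadic} uniformly in $J$. The block $i=-1$ is controlled by the energy. For $i\ge0$, the bounds on $a_m$ give
\begin{equation}\label{wdyadic}
\|\Delta_i\nabla w\|\le C_m\ell^{n/2-2s}(1+2^i\ell)^{-m},
\end{equation}
which suffices because $n/2>2s$. If $2^i\ell\ge1$, then \eqref{W3} gives the same bound for $V$. If $2^i\ell<1$, split $\nabla V$ by a smooth cut-off at $|x|\sim2^{-i}$. Estimate the inner part in $L^2$, and the outer part through its second derivatives. This gives $\|\Delta_i\nabla V\|\lesssim2^{i(2s-n/2)}$, as required.

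Now let $J\to\infty$ and use the compactness fact. All the bounds pass to the limit.
\end{proof}

\subsection{Breaking the symmetry}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
Choose $\eta$ so small that $2\eta\le\eta_*$ and $3C\eta\le2d$, where $C$ is the constant in \eqref{crude}. If $n=3$, we also require that Proposition \ref{prop:stable} hold with $\delta=d/2$ for $2\eta$-admissible coefficients. Let $t_0$, $\ep$ and $u$ be given by Proposition \ref{prop:base}.

\Step1 Let $t_j=\theta^{-j}\le t_0/T_*$. For $\kappa\ge0$, let $u+w$ be the smooth solution with
\[
w(t_j)=\kappa\,w_*(x/\ell(t_j)).
\]
Then $F=\nabla w$ solves \eqref{L} with $U_1=u+w$ and $U_2=u$. Initially $a_m(t_j)=C_ma_0(t_j)$, with $C_m$ independent of $j$ and $\kappa$.

Apply Lemma \ref{lem:smoothing} with $V=u$. A continuity argument gives $\rho_0>0$ with the following property. As long as $a_0\le\rho'\le\rho_0$, the solution continues, $a_m\le C_m\rho'$ for all $m$, and $t\|\nabla w\|_\infty\le\eta$. For $t\le t_0$, the coefficients are moreover $2\eta$-admissible. In two dimensions, the last assertion uses $w(0,t)=0$.

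Fix a small $\rho\in(0,\rho_0)$. The quantity $\max_{[t_j,t_0]}a_0$ vanishes for $\kappa=0$ and is continuous in $\kappa$ while it stays below $\rho_0$. Also $a_0(t_j)\to\infty$ as $\kappa\to\infty$. So some $\kappa$ gives a solution $u+w^j$ with
\begin{equation}\label{size}
\max_{[t_j,t_0]}a_0=\rho.
\end{equation}

\Step2 For $t\ge t_0$, estimates \eqref{crude} and \eqref{basebounds} give
\[
\frac d{dt}\|F\|\le\Big(C\sum_{i\ge0}[U_{(i)}]+\frac dt\Big)\|F\|
\]
as long as $a_0\le\rho_0$. The sum is integrable on $[t_0,\infty)$, so $a_0\le C(t_0)\rho$. Taking $\rho$ small, we find that $u+w^j$ is global, and that $a_m\le C_m\rho$ on $[t_j,\infty)$, uniformly in $j$.

As in \eqref{wdyadic}, these solutions satisfy \eqref{dyadic} uniformly. Also $\|w^j(t_j)\|_{H^1}\le C\rho\,t_j^d\to0$. By the compactness fact, a subsequence converges to a global solution $\tilde u$ with datum $u_0$. It has all the regularity stated in the theorem, and it satisfies \eqref{energy}.

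\Step3 Since $\omega_1>2/s$, we have $a_0\le t^{-\omega_1}\mathcal N$ for $t\le1$. By \eqref{size} and Proposition \ref{prop:growth},
\[
\rho\le C\|\nabla w^j\|_{L^2(Q)},
\]
where $C$ and the compact set $Q\subset\R^n\times(0,t_0]$ do not depend on $j$. The convergence is smooth on $Q$. Hence $\tilde u\ne u$.

The solution $\tilde u$ is not axisymmetric. For $n=2$, an axisymmetric solution solves the fractional heat equation, and so it equals $u$. For $n=3$, axisymmetry, Proposition \ref{prop:stable} and \eqref{size} would give, for $t'<t\le t_0$,
\[
\|\nabla(\tilde u-u)(t)\|\le C(t/t')^{d/2}\rho\,t'^{\,d}.
\]
The right side tends to zero as $t'\to0$, which contradicts $\nabla\tilde u\ne\nabla u$ on $Q$.

The rotations that fix $\tilde u$ thus form a proper closed subgroup of the circle, which is finite. Since $u_0$ is axisymmetric, the fields $R_\vartheta\tilde u(R_{-\vartheta}x,t)$ give a continuum of distinct solutions with datum $u_0$.

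\Step4 The datum \eqref{datum} does not depend on $\mu\in(0,1]$. Given $\alpha$, take $\lambda\ge1/\alpha$, carry out the construction with $\mu=(\alpha\lambda)^{-2}$, and apply \eqref{scaling}. This gives solutions for the given $\alpha$, with datum $\lambda^{2s-1}u_0(\lambda x)$. For $0\le\sigma<\sigma_c$, its $H^\sigma$-norm is $O(\lambda^{\sigma-\sigma_c})$ as $\lambda\to\infty$. This proves the last assertion of the theorem.
\end{proof}

\end{document}
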